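\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\Rad}{\mathcal R}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\fat}{fat}

\title{\bf On Equivalence of Martingale Complexities and Deterministic Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Upper bounds on the supremum of a collection of martingales have deterministic counterparts, the regret inequalities of online learning. We prove that lower bounds have such counterparts too, and obtain two characterizations that hold for every class of bounded functions and every horizon $n$. First, sequential Rademacher complexity, and hence minimax regret, is within universal constants of $n$ times the best margin of a midpoint tree of depth $n$ in two copies of the convex hull of the class. Descriptions by the fat-shattering dimension necessarily lose a logarithm. Second, online discrepancy against an adaptive adversary is within a factor $2$ of the largest local time at zero of a martingale in the symmetric convex hull. It follows that in every normed space of dimension at least two, no online rule for choosing signs improves on random signs by more than a factor $6$. For sign vectors with at most $d$ nonzero entries, we determine the order of the online discrepancy for all horizons and dimensions. In high dimension it is $n^{(2^{d-1}-1)/(2^d-1)}$.
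\end{abstract}

\section{Introduction}

Let $\F$ be a nonempty class of functions from a set $\X$ to $[-1,1]$, and let $\epsilon_1,\ldots,\epsilon_n$ be independent uniform signs. The sequential Rademacher complexity of $\F$ is
\[
\Rad_n(\F)=\sup_{x}\ \E\sup_{f\in\F}\sum_{t=1}^n\epsilon_t f(x_t),
\]
where $x$ ranges over predictable processes $x_t=x_t(\epsilon_1,\ldots,\epsilon_{t-1})\in\X$. This quantity governs uniform laws of large numbers for martingales, as well as the minimax regret of online prediction with linear or absolute loss \cite{RST15a,RST15b}. Rakhlin and Sridharan \cite{RS17} showed that an upper bound on it can be exchanged for a tail bound, or for an inequality that holds on every sequence. We pursue the other half of this correspondence, guided by two questions:
\begin{enumerate}
\item[(a)] Is there a deterministic geometric quantity that determines $\Rad_n(\F)$ up to constants for every class, as the Littlestone dimension does for binary classes?
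\item[(b)] How small can the supremum be kept when the signs are chosen by an online algorithm instead of a coin?
\end{enumerate}
We answer both. For (a), the quantity is the best margin $\delta_n(\F)$ of a midpoint tree of depth $n$ in $\conv\F\times\conv\F$. For (b), the value $D_n(\F)$ of the sign-choosing game is described by a martingale local time $L_n(\F)$. Theorems~\ref{thm:trees} and~\ref{thm:local} state that
\[
\tfrac12\, n\,\delta_n(\F)\le \Rad_n(\F)\le 24\, n\,\delta_n(\F),
\qquad
\tfrac12 L_n(\F)\le D_n(\F)\le L_n(\F).
\]
The first statement removes the randomness from a probabilistic quantity. The second introduces randomness into a combinatorial game, and thereby makes its value computable in cases of interest.

A classical example shows what to expect. In the Euclidean plane, let $x_t$ be a unit vector orthogonal to $S_{t-1}=\sum_{s<t}\epsilon_sx_s$, as in \cite{Spe77}. Then $\norm{S_n}=\sqrt n$ for \emph{every} sequence of signs, so no rule for choosing them does better than a coin. Put $f_t=S_t/\sqrt n$. These points form a binary tree in the unit disc, in which each node is the midpoint of its children and each edge has length $n^{-1/2}$. Viewed as linear functionals, they also form a martingale with $f_{t-1}(x_t)=0$ and $|f_t(x_t)|=n^{-1/2}$. The number $\sqrt n$ is thus a discrepancy, a total tree length and a local time at once.

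On the real line the picture breaks down. Random signs still give order $\sqrt n$, but greedy signs keep the sum in $[-1,1]$, and a midpoint tree of depth $n$ in $[-1,1]$ has margin at most $1/n$. Our results say that a second direction is all that is needed to repair it.

\paragraph{Informal:} Up to universal constants, the worst-case expected supremum of the martingales indexed by a class equals the total length of the best tree in two copies of its convex hull. In a normed space of dimension at least two, it also equals the norm that an adversary can force against all signs.

\medskip
For binary classes, $\Rad_n\asymp\sqrt{n\min\{n,\mathrm{Ldim}\}}$ by \cite{BPS09,Alon21}. For real-valued classes, the best general bounds known to us use the sequential fat-shattering dimension \cite{RST15a,BDR21}, and differ by a factor of order $\log n$. Block, Dagan and Rakhlin \cite{BDR21} close this gap under a growth assumption, and give an upper bound by majorizing measures. Midpoint trees were introduced by James \cite{Jam72}, and underlie the renorming theorems of Enflo \cite{Enf72} and Pisier \cite{Pis75}. The closest quantitative result is due to Garc\'ia-Lirola and Raja \cite{GR21}. It relates trees in the unit ball of a Banach space, measured in the norm of that space, to the best modulus of convexity under renorming. In Theorem~\ref{thm:trees} the convex set and the norm are unrelated, and the constants are universal.

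The game in (b) is Spencer's balancing game \cite{Spe77}. Lagarias \cite{Lag77} and B\'ar\'any \cite{Bar79} studied it for a finite set of vectors and an infinite horizon. Sharp finite-horizon results concern particular families: the cube \cite{Spe86}, the Euclidean ball with loss measured in $\ell_\infty$ \cite{GK26}, and the edges of a graph, which is the carpool problem \cite{Ajt98,Wen26}. The bound $D_n\lesssim\Rad_n$ was used for Littlestone classes in \cite{Alon21}. We know of no earlier characterization for arbitrary families, or for arbitrary norms.

Section~\ref{sec:trees} treats question (a), and Section~\ref{sec:game} treats question (b). In Section~\ref{sec:banach} we show that the two answers agree in normed spaces. Section~\ref{sec:sparse} concerns sparse vectors, for which they differ and a new family of exponents appears. The lemmas are proved in the Appendix.

\section{Trees in a General Class of Functions}
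\label{sec:trees}

\begin{definition}
Let $B$ be a convex subset of a normed space. A \emph{$\delta$-tree of depth $n$} in $B$ is a family of points $p_v\in B$, indexed by the sign sequences $v$ of length at most $n$, such that for $|v|<n$,
\[
p_v=\tfrac12(p_{v+}+p_{v-})\qquad\text{and}\qquad \norm{p_{v\pm}-p_v}\ge\delta .
\]
Equip $\conv\F\times\conv\F$ with the norm $\norm{(f,g)}=\max\{\norm f_\infty,\norm g_\infty\}$. We write $\delta_n(\F)$ for the supremum of all $\delta\ge0$ for which this set contains a $\delta$-tree of depth $n$.
\end{definition}

\begin{theorem}
\label{thm:trees}
For every class $\F$ and every $n\ge1$,
\[
\tfrac12\, n\,\delta_n(\F)\le\Rad_n(\F)\le 24\, n\,\delta_n(\F).
\]
\end{theorem}

Only one scale enters, and the margin is required at every node. The real line shows that the second copy cannot be dropped.

We start from a dual form of $\Rad_n$. It is a version of the duality between martingale type and cotype \cite{Pis75}, and of the maximal variation of Mertens and Zamir \cite{MZ77}.

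\begin{lemma}
\label{lem:variation}
We have $\Rad_n(\F)=\sup\E\sum_{t=1}^n z_t(x_t)=\sup\E\sum_{t=1}^n\norm{z_t}_\infty$. The suprema are over dyadic martingales $f_t=f_{t-1}+\epsilon_tz_t$ with values in $\conv\F$, and over predictable processes $x$.
\end{lemma}

The difficulty is to pass from a martingale that is long on average to one that is long on every path. We use two more lemmas. The first shows that convex combinations may be inserted between the levels of a tree at little cost. Its idea comes from the convexification arguments in \cite{Enf72,Cep98}.

\begin{lemma}
\label{lem:hull}
Let $B$ be a compact convex subset of a finite-dimensional normed space, and let $\delta>0$. Let $C_j$ be the convex hull of the roots of all $\delta$-trees of depth $j$ in $B$. If $p,q\in C_j$ and $\norm{p-q}\ge6\delta$, then $(p+q)/2\in C_{j+1}$.
\end{lemma}

The second supplies a potential, which counts the expected number of long steps still available from a point.

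\begin{lemma}
\label{lem:potential}
Let $K$ be a compact convex subset of a finite-dimensional normed space, and let $\rho>0$. There is a bounded concave function $\Psi:K\to[0,\infty)$ with the following properties, in which $\bar\Psi(m,z)=\frac12(\Psi(m+z)+\Psi(m-z))$.
\begin{enumerate}
\item[(i)] If $m\pm z\in K$, then $\Psi(m)\ge\lfloor\norm z/\rho\rfloor^2+\bar\Psi(m,z)$.
\item[(ii)] For every $f\in K$ there is a finitely valued random pair $(m,z)$ with $\E m=f$ and $m\pm z\in K$, such that always $z=0$ or $\norm z\ge\rho$, and
\[
\E\big[\bar\Psi(m,z)\ind{z\ne0}\big]>\Psi(f)-\tfrac32 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:trees}}]
Along a random path, a $\delta$-tree in $\conv\F\times\conv\F$ is a pair of dyadic martingales, whose increments satisfy $\norm{z_t}_\infty+\norm{z'_t}_\infty\ge\delta$. Lemma~\ref{lem:variation} gives $n\delta\le2\Rad_n(\F)$.

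For the other inequality, fix $0<R<\Rad_n(\F)$ and a dyadic martingale in $\conv\F$ with $\E\sum_t\norm{z_t}_\infty\ge R$. Let $K$ be the convex hull of its finitely many values. Put $\rho=R/(4n)$, take $\Psi$ from Lemma~\ref{lem:potential}, and let $M=\sup_K\Psi$. Property (i), summed along the martingale, and the Cauchy--Schwarz inequality give
\begin{equation}
\label{eq:M}
M\ge\E\sum_{t=1}^n\lfloor\norm{z_t}_\infty/\rho\rfloor^2\ge\frac1n\Big(\frac R\rho-n\Big)^2=9n .
\end{equation}
On $K\times K$, define the concave function $U(f,f')=\Psi(f)+\Psi(f')$ and the sets $A_c=\{U\ge c\}$. We claim that
\begin{equation}
\label{eq:claim}
A_{c+3}\subseteq\conv\Big\{\tfrac12(q^++q^-):\ q^\pm\in A_c,\ \norm{q^+-q^-}\ge\rho\Big\}
\qquad\text{for all }c\ge\tfrac32M .
\end{equation}

Let $(f,f')\in A_{c+3}$. Apply (ii) independently to $f$ and to $f'$, obtaining $(m,z)$ and $(m',z')$. Set
\[
p=(m,m'),\qquad \psi=\bar\Psi(m,z)\ind{z\neq0}+\bar\Psi(m',z')\ind{z'\ne0}.
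\]
Then $\E p=(f,f')$ and $\E\psi>c$. Since $\Psi$ is concave and nonnegative, $U(p)\ge\psi$ for every outcome. Call an outcome \emph{active} if both $z$ and $z'$ are nonzero. We always have $\psi\le2M$, and $\psi\le M$ for an outcome that is not active.

In an active outcome, the two copies can be moved so that the potential does not depend on the direction of the move. Let $\gamma=\frac12(\Psi(m+z)-\Psi(m-z))$, and define $\gamma'$ likewise. Concavity gives $\Psi(m+sz)\ge\bar\Psi(m,z)+s\gamma$ for $|s|\le1$. Choose $s,s'$ with $\max\{|s|,|s'|\}=1$ and $s\gamma+s'\gamma'=0$. Then $y=(sz,s'z')$ satisfies
\begin{equation}
\label{eq:neutral}
\norm y\ge\rho,\qquad p\pm y\in K\times K,\qquad U(p\pm y)\ge\psi .
\end{equation}

It remains to deal with the fluctuations of $\psi$. The distributions on our finite set of outcomes that give $\psi$ the mean $\E\psi$ form a section of a simplex by a hyperplane. The extreme points of this section have at most two atoms, and our distribution is a mixture of them. Consider one such extreme point, with weight $\theta\ge\frac12$ on an outcome $a$ and weight $1-\theta$ on an outcome $b$. The outcome $a$ is active, since otherwise
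\[
\E\psi=\theta\psi_a+(1-\theta)\psi_b\le\theta M+2(1-\theta)M\le\tfrac32M\le c .
\]
By \eqref{eq:neutral} and concavity, both points $q^\pm=\theta(p_a\pm y_a)+(1-\theta)p_b$ lie in $A_c$. Their distance is $2\theta\norm{y_a}\ge\rho$, and their midpoint is $\theta p_a+(1-\theta)p_b$. Averaging these midpoints over the mixture returns $(f,f')$. This proves \eqref{eq:claim}.

Now take $B=K\times K$ and $\delta=\rho/6$ in Lemma~\ref{lem:hull}. Starting from $C_0=B$, that lemma and \eqref{eq:claim} show by induction that $A_{3M/2+3j}\subseteq C_j$ for all $j$. By \eqref{eq:M}, $\frac32M+3n<2M=\sup U$, so $C_n$ is nonempty. Hence $\delta_n(\F)\ge R/(24n)$, and we let $R$ increase to $\Rad_n(\F)$.
\end{proof}

\subsection{Comparison with the fat-shattering dimension}

The sequential fat-shattering dimension $\fat_\alpha$ asks that every leaf function lie on the correct side of a threshold at each node above it. A midpoint tree asks only that the averages over the two subtrees be separated. The following standard example shows that this difference matters, even for convex classes.

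Let $n=4^m$ and $\X=\{1,\ldots,n\}$. Let $\F$ consist of all sums $\sum_{k=1}^m2^{-k}u_k$, where $u_k:\X\to[-1,1]$ is constant on each of $4^k$ consecutive blocks of equal length. With $x_t=t$, Khintchine's inequality gives $\Rad_n(\F)\ge m\sqrt{n/2}$.

On the other hand, drop the terms with $k>k_0$, and round the remaining $u_k$ to within $4^{k-k_0}$. The resulting error is at most $3\cdot2^{-k_0}$ in the uniform norm. The logarithm of the number of rounded functions is $O\big(\sum_{k\le k_0}4^k(k_0-k+1)\big)=O(4^{k_0})$. A tree of depth $j$ shattered at scale $\alpha$ yields $2^j$ functions at mutual distance at least $\alpha$. Therefore $\fat_\alpha(\F)=O(\alpha^{-2})$.

The unit ball of an infinite-dimensional Hilbert space has $\fat_\alpha\asymp\alpha^{-2}$ and $\Rad_n=\sqrt n$. So a class whose fat-shattering dimensions are at most a constant multiple of those of another class can have complexity larger by a factor of order $\log n$.

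\section{Deterministic Balancing}
\label{sec:game}

\subsection{The game}

In round $t$, an adversary presents $x_t\in\X$ and a player answers with a sign $\sigma_t$. Both see the past. The player pays
\[
\max_{t\le n}\ \sup_{f\in\F}\Big|\sum_{s\le t}\sigma_sf(x_s)\Big|,
\]
and the \emph{online discrepancy} $D_n(\F)$ is the value of this game. A strategy of the adversary that forces a given payment does so for every sequence of signs, so randomization does not help the player.

We regard a position $S$ as a formal signed sum of points of $\X$, and extend functions linearly to such sums. Put $\K=\conv(\F\cup-\F)$ and $\norm S=\sup_{f\in\K}f(S)$. For $\lambda\ge0$, the positions from which the player can stay within $\lambda$ for $k$ more rounds are
\[
W_0=\{S:\norm S\le\lambda\},\qquad
W_k=\{S\in W_0:\ \forall x\in\X\ \exists\sigma\in\{\pm1\},\ S+\sigma x\in W_{k-1}\}.
\]
By induction $W_k\subseteq W_{k-1}$, and $D_n(\F)=\inf\{\lambda:0\in W_n\}$.

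\begin{definition}
An \emph{admissible process} of length $n$ consists of a $\K$-valued martingale $(f_t)_{t=0}^n$ on a finite filtered probability space with trivial initial $\sigma$-field, and a predictable $\X$-valued process $(x_t)_{t=1}^n$. Its local time increments are
\[
\ell_t=|f_t(x_t)|\,\ind{f_{t-1}(x_t)=0}.
\]
We write $L_n(\F)$ for the supremum of $\E\sum_{t=1}^n\ell_t$ over admissible processes.
\end{definition}

The name comes from Tanaka's formula for a simple random walk. Lemma~\ref{lem:variation} says that regret measures all the variation of a martingale at the queried points. The next theorem says that discrepancy measures the part of this variation that is spent at zero.

\begin{theorem}
\label{thm:local}
For every class $\F$ and every $n\ge1$,
\[
\tfrac12L_n(\F)\le D_n(\F)\le L_n(\F).
\]
\end{theorem}

\subsection{Existence of strategies}

The upper bound certifies that a strategy exists by means of a potential, in the spirit of \cite{RS17}. The lower bound passes to convex hulls of winning sets, as B\'ar\'any did for the infinite horizon \cite{Bar79}.

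\begin{proof}[\textbf{Proof of Theorem~\ref{thm:local}}]
For the upper bound, let
\[
\Phi_k(S)=\sup\Big\{f_0(S)+\E\sum_{t=1}^k\ell_t\Big\},
\]
where the supremum is over admissible processes of length $k$. Then $\Phi_0(S)=\norm S$ and $\Phi_n(0)=L_n(\F)$. Appending a constant step shows that $\Phi_k\ge\Phi_{k-1}$. We claim that for all $S$ and $x$,
\begin{equation}
\label{eq:admissible}
\min_{\sigma\in\{\pm1\}}\Phi_{k-1}(S+\sigma x)\le\Phi_k(S).
\end{equation}
Suppose not. Then there are two admissible processes of length $k-1$, with initial points $f_0^\pm$ and expected local times $\Lambda^\pm$, such that
\[
V^\pm:=f_0^\pm(S)\pm f_0^\pm(x)+\Lambda^\pm>\Phi_k(S).
\]
Since $f_0^\pm(S)+\Lambda^\pm\le\Phi_{k-1}(S)\le\Phi_k(S)$, we have $f_0^+(x)>0>f_0^-(x)$. Choose $a\in(0,1)$ so that $f_0=af_0^++(1-a)f_0^-$ vanishes at $x$.

Form a process of length $k$ that starts at $f_0$ and has $x_1=x$. It moves to $f_0^+$ or $f_0^-$ with probabilities $a$ and $1-a$, and then follows the corresponding process. Its value in the definition of $\Phi_k(S)$ is $aV^++(1-a)V^->\Phi_k(S)$, a contradiction. By \eqref{eq:admissible}, the player can maintain $\norm{S_t}\le\Phi_{n-t}(S_t)\le L_n(\F)$ in every round.

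For the lower bound, take $\lambda$ with $0\in W_n$, and put $h_k(f)=\sup_{S\in W_k}f(S)$. For $f\in\K$ and $k\le n$ we have $0\le h_k(f)\le\lambda$. Fix an admissible process and a time $t$, condition on the past, and let $k=n-t+1$. For each $S\in W_k$ there is a sign $\sigma$ such that both $S$ and $S+\sigma x_t$ belong to $W_{k-1}$. Hence
\[
h_{k-1}(f_t)\ge f_t(S)+\big(\sigma f_t(x_t)\big)_+ .
\]
If $f_{t-1}(x_t)=0$, then $f_t(x_t)$ has conditional mean zero, and the last term has conditional mean $\frac12\E_{t-1}\ell_t$ for either sign $\sigma$. Otherwise $\ell_t=0$. In both cases, taking conditional expectations and then the supremum over $S$ gives
\[
\E_{t-1}h_{n-t}(f_t)\ge h_{n-t+1}(f_{t-1})+\tfrac12\E_{t-1}\ell_t .
\]
Summing over $t$, we obtain $\lambda\ge\E h_0(f_n)\ge\frac12\E\sum_t\ell_t$.
\end{proof}

\section{Results in Banach Spaces}
\label{sec:banach}

When the adversary may combine two points, most of the variation of a martingale can be moved to zero.

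\begin{theorem}
\label{thm:convex}
Let $\X$ be a symmetric convex subset of a real vector space. Let $\F$ be a symmetric set of linear functionals that are bounded by $1$ on $\X$. Then
\[
\tfrac14\big(\Rad_n(\F)-\sqrt n\big)\le D_n(\F)\le\Rad_n(\F).
\]
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:convex}}]
The upper bound is the method of conditional expectations. Let $\Gamma_k(S)$ be the supremum of $\E\|S+\sum_{t\le k}\epsilon_tx_t\|$ over predictable processes. Then $\Gamma_k(S)\ge\norm S$, and $\Gamma_k(S)\ge\frac12\sum_\sigma\Gamma_{k-1}(S+\sigma x)$ for every $x$. So the player can keep $\Gamma_{n-t}(S_t)\le\Gamma_n(0)=\Rad_n(\F)$.

For the lower bound, fix $R<\Rad_n(\F)$. By Lemma~\ref{lem:variation}, there are a martingale $f_t=f_{t-1}+\epsilon_tz_t$ in $\conv\F$ and a predictable process $u$ with $\E\sum_tz_t(u_t)\ge R$. Let $\X_0$ be the finite set of all values of $\pm u_t$, and put $|f|=\max_{v\in\X_0}f(v)$. Choose $v_t\in\X_0$ predictably with $f_{t-1}(v_t)=|f_{t-1}|$.

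Since $|f_t|^2\ge f_t(v_t)^2=\big(|f_{t-1}|+\epsilon_tz_t(v_t)\big)^2$, we have
\[
\sum_{t=1}^n\E z_t(v_t)^2\le\E|f_n|^2\le1,
\qquad\text{and so}\qquad \E\sum_{t=1}^n|z_t(v_t)|\le\sqrt n .
\]
There is a predictable $a_t\in[-1,1]$ with $f_{t-1}(u_t)=a_tf_{t-1}(v_t)$. The point $x_t=(u_t-a_tv_t)/2$ lies in $\X$ and satisfies $f_{t-1}(x_t)=0$. Therefore
\[
\ell_t=|z_t(x_t)|\ge\tfrac12\big(z_t(u_t)-|z_t(v_t)|\big).
\]
It follows that $L_n(\F)\ge\frac12(R-\sqrt n)$, and Theorem~\ref{thm:local} completes the proof.
\end{proof}

\begin{corollary}
\label{cor:banach}
Let $E$ be a real normed space of dimension at least two, let $\X$ be its unit ball, and let $\F$ be the dual unit ball. Then
\[
\tfrac16\Rad_n(\F)\le D_n(\F)\le\Rad_n(\F).
\]
Moreover, there is a predictable process $x$ in the unit ball such that
\[
\Big\|\sum_{t=1}^n\epsilon_tx_t\Big\|\ge\tfrac16\Rad_n(\F)\qquad\text{for every }\epsilon\in\{\pm1\}^n .
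\]
\end{corollary}

\begin{proof}
By John's theorem, a two-dimensional subspace of $E$ carries a Euclidean norm with $\norm x\le|x|_2\le\sqrt2\norm x$. The orthogonal strategy from the Introduction gives $D_n\ge\sqrt{n/2}$. Theorem~\ref{thm:convex} then yields $\Rad_n\le(4+\sqrt2)D_n<6D_n$. The adversary can therefore force the norm above $\Rad_n/6$ at some time, and present the zero vector afterwards.
\end{proof}

An in-expectation lower bound is thus amplified to one that holds on every path. Nothing similar is true offline. Any $n$ vectors in the unit ball of $\ell_\infty^n$ can be balanced to $O(\sqrt n)$ \cite{Spe85}, although random signs may give order $\sqrt{n\log n}$. Talagrand \cite{Tal04} even constructed a space of infratype $2$ that does not have type $2$.

It is known that for $r\in(1,2]$, martingale type $r$ implies $\Rad_n=O(n^{1/r})$, and that this growth implies martingale type $p$ for every $p<r$ \cite{Pis75,RS17}. By Corollary~\ref{cor:banach}, both statements hold with $D_n$ in place of $\Rad_n$. The supremum of the martingale types of a Banach space can therefore be read off from a game without randomness.

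\section{Finer Control for Sparse Vectors}
\label{sec:sparse}

Without convexity of $\X$, the discrepancy can be polynomially smaller than $\Rad_n$. We now compute it in the online form of the Beck--Fiala setting. The class $\F$ consists of the $N$ coordinate functionals, so $\K$ is the unit ball of $\ell_1^N$. Put
\[
\alpha_j=\frac{2^{j-1}-1}{2^j-1},\qquad\text{so that}\qquad(\alpha_1,\alpha_2,\alpha_3,\alpha_4,\ldots)=\big(0,\tfrac13,\tfrac37,\tfrac7{15},\ldots\big).
\]

\begin{theorem}
\label{thm:sparse}
Let $d\ge2$ and $N\ge2d$. Let $\X\subseteq\{-1,0,1\}^N$ consist of vectors with at most $d$ nonzero entries, and suppose that it contains all such vectors with entries in $\{0,1\}$. Then for all $n\ge1$, with constants depending only on $d$,
\[
D_n(\F)\ \asymp\ Q(n,N):=\min_{1\le j\le d}\ n^{\alpha_j}N^{(d-j)/(2^j-1)} .
\]
In particular, $D_n(\F)\asymp n^{\alpha_d}$ when $N\ge n$.
\end{theorem}

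For $d=2$ this is the rate $\min\{N,n^{1/3}\}$ of the carpool problem. There the lower bound goes back to Ajtai et al.\ \cite{Ajt98}, and the matching order was established in 2026; see \cite{Wen26} for references. For $d=3$ the rate is $\min\{N^2,(nN)^{1/3},n^{3/7}\}$. We know of no earlier sharp finite-horizon bound for $d\ge3$.

The exponents come from a number system. A budget of one in $\ell_1$ pays for $k$ coordinates of size $1/k$, then for $k^2$ coordinates of size $1/k^2$, then for $k^4$ of size $1/k^4$, and so on. Using one coordinate from each level as a digit, the adversary can cancel the value of a moving coordinate to very high precision. To describe this, fix an integer $k$ with $1\le k\le N$, and define
\[
N_1=P_1=k,\qquad N_{l+1}=\min\{N,P_l\},\qquad P_{l+1}=P_lN_{l+1}\qquad(1\le l<d).
\]
Write $P=P_d$, $G(k)=P/k$ and $T(k)=P^2/k$.

\begin{lemma}
\label{lem:sparse}
With this notation, the following hold.
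\begin{enumerate}
\item[(i)] In dimension $N$, we have $L_n(\F)\le\big(2^{d+3}d^2+\frac d2\cdot\frac n{T(k)}\big)\,G(k)$.
\item[(ii)] In dimension at least $2dN$, we have $L_n(\F)\ge G(k)/(2d)$ whenever $n\ge T(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sparse}}]
The sequence $P_l$ is squared until it reaches $N$, and is multiplied by $N$ from then on. At each step this is the smaller of the two operations. Hence $P=\min_{1\le j\le d}P^{(j)}$, where $P^{(j)}=k^{2^{j-1}}N^{d-j}$. Since $1-2\alpha_j=1/(2^j-1)$,
\[
T(k)^{\alpha_j}N^{(d-j)/(2^j-1)}=G(k)\,\big(P^{(j)}/P\big)^{1/(2^j-1)} .
\]
Minimizing over $j$ gives $Q(T(k),N)=G(k)$. The function $T$ increases from $T(1)=1$ to $T(N)=N^{2d-1}$, and $T(k+1)\le2^{2^d}T(k)$.

Let $k\le N$ be the largest integer with $T(k)\le n$. If $k<N$, then $n\asymp T(k)$ and $Q(n,N)\asymp G(k)$. The upper bound then follows from Lemma~\ref{lem:sparse}(i) and Theorem~\ref{thm:local}. If $k=N$, then $Q(n,N)=G(N)=N^{d-1}$. In this case the player alternates signs over the occurrences of each vector. No coordinate then exceeds the number of vectors that involve it, which is at most $2(2N+1)^{d-1}$.

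For the lower bound, make the same choice of $k$ with $N'=\lfloor N/(2d)\rfloor$ in place of $N$. Lemma~\ref{lem:sparse}(ii) and Theorem~\ref{thm:local} give $D_n(\F)\gtrsim Q(n,N')\asymp Q(n,N)$.
\end{proof}

\section{Open Questions}

\begin{enumerate}
\item For a symmetric class, does Theorem~\ref{thm:trees} hold with one copy of $\conv\F$, if an additive term $C\sqrt n$ is allowed? The proof needs two moves that cannot cancel in norm, and this is what the second copy provides.
\item Which exponents can occur as the growth rate of $D_n$ for a set system of finite Littlestone dimension? Theorem~\ref{thm:sparse} gives a sequence of them that accumulates at $1/2$. We have not tried to optimize the dependence of its constants on $d$.
\item The strategy in Theorem~\ref{thm:local} comes from a convex potential, but that potential is defined by a supremum over martingales. For which classes can a strategy of comparable quality be computed efficiently?
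\end{enumerate}

\appendix
\section{Proofs}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:variation}}]
For a dyadic martingale and a predictable process $x$, we have $\E\epsilon_tf_n(x_t)=\E z_t(x_t)$. Suprema of linear expressions over $\F$ and over $\conv\F$ agree, so $\E\sum_tz_t(x_t)\le\Rad_n(\F)$. Conversely, given $x$, choose $f_n\in\F$ to be nearly maximizing on each path, and let $f_t$ be its conditional expectations. This proves the first identity.

If $s_t$ are predictable signs, then $(s_t\epsilon_t)$ is again a sequence of independent uniform signs, and it generates the same filtration. The bound above therefore holds with $s_tz_t$ in place of $z_t$. Choosing $s_t$ and $x_t$ so that $s_tz_t(x_t)$ is close to $\norm{z_t}_\infty$ proves the second identity.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:hull}}]
Let $H_j$ be the set of roots of $\delta$-trees of depth $j$ in $B$. Then $H_0=B$, and
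\[
H_{j+1}=\{(g+g')/2:\ g,g'\in H_j,\ \norm{g-g'}\ge2\delta\}.
\]
By induction, these sets are compact and decreasing. Fix a Euclidean norm $|\cdot|_2$. Among the finitely supported distributions on $H_j$ with mean $p$, choose one that minimizes the mean of $|g|_2^2$. A minimizer exists because the convex hull of $\{(g,|g|_2^2):g\in H_j\}$ is compact.

Suppose two of its atoms were at distance at least $2\delta$. Their midpoint would lie in $H_{j+1}\subseteq H_j$, and moving equal small masses from the two atoms to it would lower the objective. So all atoms are within $2\delta$ of each other, and hence within $2\delta$ of $p$.

Represent $q$ in the same way. Each atom for $p$ is at distance at least $2\delta$ from each atom for $q$, so the midpoint of any such pair lies in $H_{j+1}$. The point $(p+q)/2$ is an average of these midpoints.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:potential}}]
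Let $\Psi_0=0$, and define
\[
\Psi_{j+1}(f)=\sup\E\big[(1+\bar\Psi_j(m,z))\ind{z\ne0}\big].
\]
The supremum is over finitely valued pairs $(m,z)$ with $\E m=f$ and $m\pm z\in K$, such that always $z=0$ or $\norm z\ge\rho$. Each $\Psi_j$ is nonnegative. It is concave, because such pairs can be mixed. By induction, $\Psi_{j+1}\ge\Psi_j$.

Choose a Euclidean norm with $|z|_2\ge\norm z/\rho$, and let $b=\max_{f\in K}|f|_2^2$. We show by induction that $\Psi_j(f)\le b-|f|_2^2$. If $\norm z\ge\rho$, the parallelogram law gives
\[
1+\bar\Psi_j(m,z)\le1+b-|m|_2^2-|z|_2^2\le b-|m|_2^2 .
\]
If $z=0$, the integrand is $0\le b-|m|_2^2$. Jensen's inequality completes the induction.

Thus $\Psi=\sup_j\Psi_j$ is bounded, nonnegative and concave. For (ii), take $j$ with $\Psi_{j+1}(f)>\Psi(f)-\frac14$, and a pair $(m,z)$ that attains $\Psi_{j+1}(f)$ to within $\frac14$.

For (i), deterministic pairs show that $\Psi(m)\ge1+\bar\Psi(m,z)$ whenever $m\pm z\in K$ and $\norm z\ge\rho$. Let $k=\lfloor\norm z/\rho\rfloor$. If $k=0$, then (i) is concavity. If $k\ge1$, apply the preceding inequality with the step $z/k$. It shows that $i\mapsto\Psi(m+iz/k)+i^2$ is a concave sequence on $\{-k,\ldots,k\}$. Comparing its value at $0$ with the average of its values at $\pm k$ gives (i).
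\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:sparse}(i)}]
Put $\delta=1/P$. For $\theta>0$, let $\varphi_\theta(s)=\sup_{|u|\le\theta}(us-u^2/2)$ be the Huber function. It is convex and even, and $0\le\varphi_\theta(s)\le\theta|s|$. If $|s|\le\theta-\delta$ and $\xi$ is a real random variable with mean zero, then taking $u=s+\delta\operatorname{sign}\xi$ gives
\begin{equation}
\label{eq:huber}
\E\varphi_\theta(s+\xi)-\varphi_\theta(s)\ge\delta\,\E|\xi|-\delta^2/2 .
\end{equation}

For a family $I=(I_1,\ldots,I_d)$ of sets of coordinates with $|I_l|=N_l$, define
\[
w_I(f)=\sum_{i=1}^N\varphi_{2/k}\big(f(i)\big)
+\sum_{r=1}^d\ \sum_{(i_1,\ldots,i_r)\in I_1\times\cdots\times I_r}\ \sum_{s\in\{\pm1\}^r}
\varphi_{2d/P_r}\Big(\sum_{l=1}^rs_lf(i_l)\Big),
\]
and let $w=\max_Iw_I$. We have $N_l\ge k$ and $N_1\cdots N_r=P_r$. So for $\norm f_1\le1$,
\begin{equation}
\label{eq:range}
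0\le w(f)\le\frac2k+\sum_{r=1}^d2^r\,\frac{2d}{P_r}\sum_{l=1}^r\frac{P_r}{N_l}\le\frac{2^{d+3}d^2}k .
\end{equation}
In the triple sum, regard the values $f(i)$, $i\in I_l$, as separate variables for different $l$. The sum is convex in each variable, and it is even in each because we sum over signs. It is therefore nondecreasing in the absolute value of each variable. Rank the coordinates by decreasing $|f(i)|$, breaking ties in a fixed way. It follows that the maximum defining $w(f)$ is attained when each $I_l$ consists of the first $N_l$ coordinates.

Consider one step of an admissible process, and condition on the past. Write $f=f_{t-1}$, $x=x_t$ and $\xi=f_t-f_{t-1}$, and let $I$ be the maximizing family for $f$ just described. Then
\[
\E_{t-1}w(f_t)-w(f)\ge\E_{t-1}w_I(f+\xi)-w_I(f).
\]
By Jensen's inequality, every term of $w_I$ makes a nonnegative contribution to the right-hand side.

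Suppose that $f(x)=0$, and list the support of $x$ as $j_1,\ldots,j_m$ in order of rank. Let $r\in\{0,\ldots,m\}$ be the largest integer such that $j_l\in I_l$ for all $l\le r$. Let $y$ be the restriction of $x$ to $j_1,\ldots,j_r$, and put $P_0=k$. If $r<m$, then $j_{r+1}\notin I_{r+1}$. This forces $N_{r+1}<N$, and so $N_{r+1}=P_r$. Since $\norm f_1\le1$, we obtain
\[
|f(j_l)|\le1/P_r\le1/k\qquad\text{for }r<l\le m .
\]
As $f(x)=0$, it follows that $|f(y)|\le d/P_r$. This also holds when $r=m$.

Because $\delta\le1/P_r\le1/k$, inequality \eqref{eq:huber} applies to each of the terms $\varphi_{2/k}(f(j_l))$ with $l>r$. When $r\ge1$, it also applies to the term $\varphi_{2d/P_r}(f(y))$. These are at most $d$ distinct terms of $w_I$. Moreover,
\[
\ell_t=|\xi(x)|\le|\xi(y)|+\sum_{l>r}|\xi(j_l)| .
\]
We conclude that
\[
\E_{t-1}w(f_t)-w(f_{t-1})\ge\delta\,\E_{t-1}\ell_t-d\delta^2/2 .
\]
The same inequality holds when $f(x)\ne0$, since then $\ell_t=0$. Summing over $t$ and using \eqref{eq:range} gives
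\[
L_n(\F)\le2^{d+3}d^2\,\frac Pk+\frac{dn}{2P}.
\]
Since $1/P=G(k)/T(k)$, this is the claim.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:sparse}(ii)}]
Write $G=G(k)=N_2\cdots N_d$. We construct a martingale of $\ell_1$-norm at most $d$, and divide it by $d$ at the end.

For each $l\in\{2,\ldots,d\}$ and each integer $i$ with $0<|i|<N_l$, one coordinate is held at the value $i/P_l$. The coordinates at level $l$ have total mass at most $N_l^2/P_l=N_l/P_{l-1}\le1$.

Another $k$ coordinates start at zero, and are moved one after another. Each is given $G^2$ rounds. In these rounds it performs a simple random walk with step $1/P$, stopped when its absolute value reaches $G/P=1/k$. Altogether we use at most $2dN$ coordinates and $kG^2=T(k)$ rounds, and the $\ell_1$-norm never exceeds $d$.

Before the walk stops, its value $a$ is a multiple of $1/P$ with $|a|<1/P_1$. It therefore has an expansion
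\[
|a|=\sum_{l=2}^d\frac{i_l}{P_l},\qquad 0\le i_l<N_l .
\]
Let $x_t$ be the indicator of the set formed by the moving coordinate and, for each $l$ with $i_l\ne0$, the level-$l$ coordinate of value $-\operatorname{sign}(a)\,i_l/P_l$. Then $x_t\in\X$, $f_{t-1}(x_t)=0$ and $\ell_t=1/P$. In all other rounds the martingale stays constant and $x_t$ is arbitrary.

Let $\mu$ be the expected number of steps that one walk takes, and let $\pi$ be the probability that it stops within its $G^2$ rounds. By optional stopping, $\mu$ is the expected square of its final position, measured in steps. Hence $\mu\ge\pi G^2$. Clearly also $\mu\ge(1-\pi)G^2$, so $\mu\ge G^2/2$. The expected local time is thus at least $kG^2/(2P)=G/2$, and dividing by $d$ finishes the proof.
\end{proof}

\end{document}
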